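\documentclass[11pt]{amsproc}
\usepackage{amssymb}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cS{\mathcal S}
\newcommand\bt{\mathbf t}
\newcommand\sgn{\mathrm{sign}}
\newcommand\Ree{\mathrm{Re\,}}

\numberwithin{equation}{section}
\newtheorem{Defn}[equation]{Definition}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Prop}[equation]{Proposition}
\newenvironment{Proof}{\noindent\emph{Proof.}}{\hfill$\square$\medskip}

\title{\textbf{Symplectic Calabi-Yau structures on six-manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} \noindent
We show that a closed, simply connected, spin six-manifold with torsion-free homology carries a symplectic form with $c_1=0$ whenever the quartic $x^3\,(p_1\cdot x)$ on $H^2$ takes both signs. For each $b_2\ge2$ and each even $b_3$, this covers all diffeomorphism types outside a proper algebraic subset. No stabilisation is needed. Examples include $K3\times S^2$ and $(K3\#K3)\times S^2$. The proof builds the cubic form and Pontryagin class into a long neck with a circle action, and then removes the surplus homology by surgeries on Lagrangian copies of $S^1\times S^2$.
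\end{abstract}

\maketitle

\section{Introduction}

A closed, oriented, simply connected, spin six-manifold $M$ with torsion-free homology, or \emph{Wall manifold} for short, is determined up to diffeomorphism by $b_3(M)$ and the two polynomials
$$
x\mapsto x^3,\qquad x\mapsto p_1\cdot x
$$
on $H^2(M;\Z)$. Every isomorphism of these data is induced by a diffeomorphism. Any even $b_3$, integral symmetric trilinear form and linear form occur, provided that the \emph{index polynomial}
$$
\Phi_M(x)=\tfrac16x^3-\tfrac1{24}\,p_1\cdot x
$$
takes integer values \cite{Wa}. Every such $M$ has an almost complex structure with $c_1=0$ and $c_2=-p_1/2$.

Smith, Thomas and Yau \cite{STY} introduced their conifold transition in a search for ``symplectic Calabi-Yaus'', that is symplectic six-manifolds with $c_1=0$, which are not K\"ahler. They pointed out how little was known about the existence of symplectic manifolds with given Chern classes, and wondered how much of the topology of K\"ahler Calabi-Yaus would persist. We prove that almost every Wall manifold is a symplectic Calabi-Yau.

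\begin{Theorem}\label{main}
Let $M$ be a Wall manifold with $b_2\ge2$. The cohomology classes of symplectic forms on $M$ with $c_1=0$ include an open dense subset of the cone
\begin{equation}\label{cone}
\{a\in H^2(M;\R)\ :\ 0<19600\,a^3<(c_2\cdot a)^3\}.
\end{equation}
In particular, $M$ carries such a form if the quartic $x^3\,(p_1\cdot x)$ takes both signs.
\end{Theorem}

The last condition can fail only if $p_1=0$ or $p_1$ divides the cubic form. It does not involve $b_3$, which may be zero.

A folklore conjecture \cite[Conjecture 6.1]{El} predicts that a closed almost complex manifold of dimension $2n\ge6$ is symplectic if it has a class $a$ with $a^n\ne0$; see \cite{Gh} for a recent account. The results we know in this direction either prescribe coarser invariants or relax the problem. One can prescribe the fundamental group \cite{Go} or, in dimension six, the Chern numbers \cite{Ha}. One can dominate a given manifold by a symplectic one \cite{FP3}, and there is an $h$-principle for cobordisms with an overtwisted concave end \cite{EM}. With $c_1=0$, the first simply connected non-K\"ahler examples are due to Fine and Panov, who also realised every finitely presented fundamental group, and $b_3=0$ with $b_2$ unbounded \cite{FP1,FP2}. Other constructions appear in \cite{Ak,BK}. In Theorem \ref{main} the smooth manifold itself is prescribed. In dimension four, by contrast, a simply connected symplectic manifold with $c_1=0$ is homeomorphic to the K3 surface \cite{MoSz}.

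The proof has two steps. First we join two copies of the complement of a K3 surface in the quadric 3-fold by a long neck with a Hamiltonian circle action. Building six-manifolds from paths of symplectic forms on a four-manifold is an idea of McDuff \cite{McD}, which Kotschick \cite{Ko} and Tolman \cite{To} applied to K3 surfaces. With enough fixed surfaces in the neck, the cubic form and Pontryagin class of $M$ appear on a sublattice of $H^2$. But each fixed surface adds a class to $H^2$, and its genus adds to $H^3$.

The second step removes these classes. We construct many disjoint Lagrangian copies of $S^1\times S^2$ which run from one end of the neck to the other, transverse to the circle action. Each may pass a fixed surface on either side, and these choices control its class in $H_3$ and the class of its $S^2$ factor in $H_2$. A six-dimensional form of Luttinger surgery \cite{Lu,ADK} kills both. The Lagrangians are in the spirit of the tropical ones of \cite{MR}.

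Section 2 contains the geometry and Section 3 the arithmetic. Section 4 gives examples and describes the cases left open. The facts we need about one particular K3 surface are proved in the Appendix.

\section{Necks and surgeries}

We start with the surgery. A Lagrangian $L\cong S^1\times S^2$ in a symplectic six-manifold has a neighbourhood $S^1\times(-\varepsilon,\varepsilon)\times D^*S^2$ in $T^*S^1\times T^*S^2$. Cut along $S^1\times\{0\}\times D^*S^2$ and reglue by $\mathrm{id}\times\tau$, where $\tau$ is the Dehn twist of $D^*S^2$ \cite{Se}. As $\tau$ is symplectic and compactly supported, the result is symplectic. Cohomology has integer coefficients unless stated otherwise.

\begin{Lemma}\label{surgery}
Let $X$ be a symplectic Wall manifold with $c_1=0$. Let $L_j$ be disjoint Lagrangian copies of $S^1\times S^2$, with sphere factors $S_j$. Suppose the $[L_j]$ are part of a basis of $H_3(X)$ and the $[S_j]$ are part of a basis of $H_2(X)$. Then surgery on all the $L_j$ gives a symplectic Wall manifold $X'$ with $c_1=0$ and $\chi(X')=\chi(X)$. There is an isomorphism
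$$
H^2(X')\cong\{x\in H^2(X)\ :\ x(S_j)=0\ \ \forall j\}
$$
preserving $x^3$, $p_1\cdot x$ and, over $\R$, the symplectic class.
\end{Lemma}

\begin{Proof}
Let $X^\circ$ be the common complement of the neighbourhoods, which are unchanged up to diffeomorphism. Their cores have codimension three, so $X^\circ$ and $X'$ are simply connected. By Poincar\'e duality there are 3-cycles dual to the $L_j$. So the meridian two-spheres bound in $X^\circ$, and $H_2(X^\circ)=H_2(X)$.

The Dehn twist changes a cotangent disc by plus or minus the zero-section. Hence the new meridians have classes $\pm[S_j]$, and $H_2(X')=H_2(X)/\langle S_j\rangle$. This is free, so $X'$ has torsion-free homology. A class killing the $S_j$ comes from $H^2_c(X^\circ)$, so it has the same cube and pairing with $p_1$ in $X$ and $X'$. Finally $c_1$ and the symplectic class are determined by their restrictions to $X^\circ$.
\end{Proof}

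Let $(Q,\omega_Q)$ be the quadric 3-fold, with lines of area one. In the Appendix we construct a symplectic submanifold $(Z,\omega)$ of $Q$, symplectically isotopic to a smooth cubic section. Thus $Z$ is an anticanonical K3 surface. We also construct a Lagrangian solid torus $\Theta\subset Q$ meeting $Z$ in its boundary $T$. Near $T$ there are coordinates on $Z$ with
$$
\omega=dy\wedge d\beta+ds\wedge d\mu,\qquad \beta,\mu\in\R/\Z,\qquad T=\{y=s=0\},
$$
and the $\mu$-circles bound in $\Theta$. The coordinates are defined near the closure of $U=\{|y|,|s|<\rho\}$. Let $\mathbb A$ be the annulus $\{|s|<\rho\}$ with coordinates $(s,\mu)$.

Put $\Lambda=H^2(Z,T)\cong H_2(Z\backslash T)$. It sits in an exact sequence
$$
0\to H^1(T)\to\Lambda\to T^\perp\to0,\qquad T^\perp\subset H^2(Z),
$$
and products of its elements are taken in $H^2(Z)$. We write $T\in\Lambda$ for the class of a parallel torus, and $h=[\omega]\in\Lambda\otimes\R$, so that $h^2=6$. Let $\Lambda_0\subset\Lambda$ be the orthogonal complement of $h$.

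\begin{Defn}
A \emph{kink} is a closed connected oriented surface in $Z\backslash T$ which meets some slab $U\cap\{|y|<\rho'\}$ in cylinders $\{(s,\mu)=p\}$, oriented by $dy\wedge d\beta$, with $s(p)=\pm\rho/2$. These points $p\in\mathbb A$ are its \emph{pegs}, and $\sgn(p)$ is the sign of $s(p)$. A peg is \emph{essential} if some loop in the kink runs once along its cylinder and otherwise misses the slab.

A \emph{marked Lagrangian} is a closed connected oriented Lagrangian $\Sigma\subset Z$ meeting $U$ in cylinders $\{y=0,\ \mu=\mathrm{const}\}$, oriented by $ds\wedge d\beta$, each marked with a sign. Pushing the cylinders off $T$, with $y$ of the marked sign, defines a class $\Sigma\in\Lambda_0$. The components of $\Sigma\backslash T$ are its \emph{pieces}; they have classes in $H_2(Z,T)$.
\end{Defn}

\begin{Prop}\label{model}
These data can be chosen as follows.

\emph{(i)} $\Theta$ is fixed pointwise by an antisymplectic involution which preserves $Z$ and acts on $U$ by changing the signs of $y$ and $s$. The normal bundle of $Z$, trivialised along $T$ by $\Theta$, has relative Chern class $3h\in\Lambda$.

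\emph{(ii)} $T$ is primitive in $H^2(Z)$. It is represented in $\Lambda$ by a form $\kappa=f(y,s)\,dy\wedge ds$ supported in $\{\rho/2<y<\rho,\ |s|<\rho/4\}$. There is a diffeomorphism $\psi$ of $Z$, equal to the identity near $T$, with $\psi^*\omega=\omega+\kappa$.

\emph{(iii)} There are the following marked Lagrangians.
\begin{itemize}
\item Finitely many tori $F_j$, each with one non-separating cylinder. Their classes generate $\Lambda_0$, and $F_1\cdot F_2=1$.
\item A surface $G$ of genus two and class $F_2+F_3$. It has two oppositely marked cylinders, with connected complement.
\item A sphere $V$ with four cylinders of each marking.
\end{itemize}
The open cone $\cC\subset\Lambda\otimes\R$ of classes positive on all of their pieces contains a non-negative integral combination of the $F_j$.

\emph{(iv)} There are eight symplectic spheres $K_i\subset Z$, each meeting $U$ in the cylinder $\{s=\rho/2,\ \mu=0\}$. Six have area $2$ and two have area $3$, and $\sum K_i-3h\in\cC\cap\Lambda_0$.
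\end{Prop}

Fix a linear map $\eta$ sending each class in $\Lambda\otimes\R$ to a closed two-form representing it. We choose it so that $\eta(T)=\kappa$, while on some complement of $\R T$ the forms vanish on $U$. Then every $\eta(w)$ vanishes on $U_0=U\cap\{|y|<\rho/2\}$. Since $\kappa^2=\kappa\wedge\omega=0$, the form $\omega+\eta(w)$ is symplectic whenever $w$ is small modulo $\R T$. For such $w$ the $K_i$ are symplectic kinks.

\begin{Lemma}\label{perturb}
Let $\cC'\subset\cC$ be compact, and let $\Sigma$ be one of the $F_j$, $G$ or $V$. Suppose $w\in\pm\nu\,\cC'+\R T$ with $\nu>0$ sufficiently small. Then a small isotopy takes $\Sigma$ to a kink of class $\pm\Sigma$ which is symplectic for $\omega+\eta(w)$. It has one peg for each cylinder. For $G$ and $V$, half of the pegs have each sign. For $G$ and the $F_j$, all pegs are essential.

Moreover, any multiple of $T$ can be added to the class of a symplectic kink with only one peg.
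\end{Lemma}

\begin{Proof}
Since $\kappa$ vanishes near $\Sigma$, by compactness we may suppose $w=\pm\nu w'$, with $w'$ close to a fixed $w_0\in\cC$. Choose a one-form $\zeta$ on $\Sigma$ such that $d\zeta\pm\eta(w_0)$ is an area form on $\pm\Sigma$. We ask that $\zeta=\pm\varepsilon(s-s_0)\,d\beta$ on each cylinder, where $|s_0|=\rho/2$ and the sign at $s=0$ is the marked one. This is possible for small $\varepsilon>0$ because $w_0$ is positive on every piece.

Take a Weinstein neighbourhood of $\Sigma$ which is standard in $U$. On the graph of $\nu\zeta$ our form restricts to $\nu(d\zeta\pm\eta(w'))+O(\nu^2)$, so this graph is symplectic. In $U$ it consists of products of the $\beta$-circle with arcs on which $y$ is strictly monotone. Any such product is symplectic. So we may change the arcs to make $(s,\mu)$ constant near $y=0$, which gives the kink. If there is only one arc, we may also wind it any number of times around the $\mu$-circle where $y$ is small and positive. Each turn adds $\pm T$.
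\end{Proof}

\begin{Defn}\label{data}
\emph{Neck data} consist of $k>0$, real times $t_1<\dots<t_n$, and kinks $C_i$ with classes $A_i\in\Lambda$. Put $e_0=3h$ and $e_i=e_{i-1}-A_i$. Let $w(t)$ be the continuous path with $w(t_1)=0$ whose slope changes from $e_{i-1}$ to $e_i$ at $t_i$ and is otherwise constant. We require that
\begin{itemize}
\item $\omega_t=k\omega+\eta(w(t))$ is symplectic for $t_1\le t\le t_n$, and $C_i$ is symplectic for $\omega_{t_i}$;
\item $e_n=-3(h+T)$ and $w(t_n)=kT$;
\item the $A_i$ generate $\Lambda$, and some $e_j$ is zero.
\end{itemize}
\end{Defn}

Such data define a closed symplectic manifold $(X,\Omega)$, as follows. Let $\cE_i\to Z$ be a circle bundle with a connection form $\alpha_i$ of period one and curvature $d\alpha_i=\eta(e_i)$. We take it trivialised over $U_0$, with $\alpha_i=d\theta$ there. Between $t_i$ and $t_{i+1}$ we use the product of $\cE_i$ with an interval, and the symplectic form
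\begin{equation}\label{regular}
\Omega=\omega_t+dt\wedge\alpha_i.
\end{equation}

Near $t_i$ we use the usual model for a critical level, cf. \cite{GS}. Let $E_+$ be the Hermitian line bundle of $\cE_i$ and $E_-$ the dual of that of $\cE_{i-1}$, with connection forms $\alpha_\pm$. Then $E_+\otimes E_-$ has relative Chern class $A_i$. So it has a section $f_i$ cutting out $C_i$ transversally and equal to $1$ near $T$. We can choose $f_i$ to depend only on $(s,\mu)$ in a thin slab, the same for all $i$. Consider
$$
\{v_+v_-=f_i\}\subset E_+\oplus E_-,\qquad \Omega=\omega_{t_i}+\varepsilon B,\qquad B=d\big(|v_+|^2\alpha_++|v_-|^2\alpha_-\big),
$$
with $t=t_i+\varepsilon(|v_+|^2-|v_-|^2)$. We call the part where $|t-t_i|\le3\varepsilon$ the $i$th \emph{window}.

For $t>t_i$ this form differs from (\ref{regular}) by $\varepsilon\,d\big(|v_-|^2(\alpha_++\alpha_-)\big)$, whose primitive vanishes on the fibres over $Z$. Cut the primitive off where $1\le|v_+|^2-|v_-|^2\le2$, and argue symmetrically for $t<t_i$. The six-form $\omega_{t_i}^2\wedge B$ is positive except along the copy of $C_i$ where $v_\pm=0$, and there $\omega_{t_i}\wedge B^2>0$. So $\Omega$ is symplectic for small $\varepsilon$. This completes the \emph{neck}. It has a circle action with moment map $t$ and fixed surfaces $C_i$, and over a neighbourhood of $T$ it is a product.

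By the symplectic neighbourhood theorem, a shell around $Z$ in $(Q,k\omega_Q)$ is given by (\ref{regular}) with $i=0$ and $t$ slightly less than $t_1$. So for small $\varepsilon$ we can close this end of the neck with the complement of a neighbourhood of $Z$. Near $T$ the identification can be made equivariant for the involution of (\ref{model})(i), and then $\Theta$ enters the neck along $T\times\{\theta=0\}$. Since $\omega_{t_n}=k\psi^*\omega$ and $e_n=-\psi^*e_0$, we close the other end in the same way using $\psi$.

To describe the topology of $X$, consider tuples $x=(\lambda_-,\lambda_+,x_1,\dots,x_n)$, with the $x_i$ taken up to a common translation. Define $u_i$ and the \emph{defect} $D(x)$ in $\Lambda\otimes\R$ by
$$
u_1=\lambda_-h,\qquad u_{i+1}=u_i+(x_{i+1}-x_i)e_i,\qquad D(x)=u_n-\lambda_+(h+T).
$$

\begin{Theorem}\label{neck}
$X$ is a Wall manifold with $c_1=0$ and $\chi(X)=-40+\sum\chi(C_i)$. The group $H^2(X)$ is the lattice of integral tuples whose defect vanishes in $H^2(Z)$, and $[\Omega]=(k,k,t_1,\dots,t_n)$. Moreover
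\begin{align}
x^3&=2\lambda_-^3+2\lambda_+^3+\sum(x_{i+1}-x_i)(u_i^2+u_i\cdot u_{i+1}+u_{i+1}^2),\label{cube}\\
c_2\cdot x&=8(\lambda_-+\lambda_+)+24(x_n-x_1)+\sum u_i\cdot A_i.\label{ctwo}
\end{align}
\end{Theorem}

\begin{Proof}
The Euler characteristic is that of the two ends plus that of the fixed set. The class $c_1$ vanishes on the ends, as $Z$ is anticanonical. It vanishes on the neck, whose tangent bundle is $TZ\oplus\C$ outside codimension four. The overlaps have $H^1=0$, so $c_1(X)=0$.

Cut $X$ along a level $Z\times S^1$ where $e_j=0$. This exhibits $X$ as a fibre sum of manifolds $Y_\pm$, each obtained from $Q$ by successively blowing up the kinks on one side, inside the proper transform of $Z$. An exceptional sphere meets $Z$ once, so $Y_\pm\backslash Z$ and $X$ are simply connected.

The group $H^2(Y_-\backslash Z)=H^2(Y_-)/[Z]$ has a basis restricting to $h,e_1,\dots,e_{j-1}$ on $Z$, and similarly for $Y_+$. The groups $H^3(Y_\pm\backslash Z)$ are extensions of subgroups of $H^2(Z)$ by $H^3(Y_\pm)$, so they are torsion-free. The Mayer-Vietoris sequence now gives $H^2(X)$, with $x_{j+1}-x_j$ coming from $H^1(Z\times S^1)$. The defect has image $T^\perp$ in $H^2(Z)$, with cokernel $\Z$. So $H^3(X)$, and hence all the homology of $X$, is torsion-free.

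Here is a form $\Omega_x$ representing $x$. Choose a function $\phi(t)$ equal to $x_i$ on the $i$th window, and constant before the first window and after the last. On the neck put
$$
\Omega_x=\lambda_-\omega+\eta\Big(\int^t\dot w\,d\phi\Big)+d\phi\wedge\alpha.
$$
On the ends take $\lambda_\pm\omega_Q$, modified radially so as to be pulled back from $Z$ in the shell. At the second end the two definitions differ by an exact form $d\zeta$ on $Z$ representing $D(x)$, and we interpolate by cutting off $\zeta$. This identifies $[\Omega]$, and integrating $\Omega_x^3$ gives (\ref{cube}).

For (\ref{ctwo}), cut on both sides of every window. Then $X$ is the fibre sum of two copies of $Q$, of $\PP^1$-bundles over $Z$, and of one conic bundle over $Z$ for each window. A fibre sum is bordant to the disjoint union of its summands, over their normal crossing union, and $x$ is pulled back from this union. So $p_1\cdot x$ is a sum of contributions.

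The quadrics give $2\lambda_\pm$. The $\PP^1$-bundles give $(x_{i+1}-x_i)(e_i^2-48)$. On the $i$th conic bundle $x$ is the pull-back of $u_i$. Localisation gives $(e_i-e_{i-1})\cdot u_i$ from its two fixed sections and $-2u_i\cdot A_i$ from $C_i$, for a total of $-3u_i\cdot A_i$. Finally
$$
\sum(x_{i+1}-x_i)e_i^2-\sum u_i\cdot A_i=u_n\cdot e_n-u_1\cdot e_0=-18(\lambda_-+\lambda_+).
$$
Adding up and using $c_2=-p_1/2$ gives (\ref{ctwo}).
\end{Proof}

We now find the Lagrangians. For a peg $p$ on $C_i$, write $t_p=t_i$ and $x_p=x_i$. A set $J$ of pegs is \emph{balanced} if
$$
\sum_{p\in J}\sgn(p)=0=\sum_{p\in J}\sgn(p)\,t_p.
$$
It is \emph{short} if its \emph{drift} $d_J(t)=\sum_{p\in J}\sgn(p)\max(t-t_p,0)$ satisfies $|d_J(t)|<k\rho/4$ for all $t$. Fix a 2-chain $\Delta$ in $Z$ bounded by a $\mu$-circle of $T$.

\begin{Theorem}\label{threads}
For small $\varepsilon$ there are pairwise disjoint Lagrangians $L_J\cong S^1\times S^2$ in $X$, one for each short balanced set $J$ (including $\emptyset$), with the following properties.

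\emph{(a)} The sphere factor $S_J$ of $L_J$ satisfies
$$
x(S_J)=\pm\langle D(x),\Delta\rangle\pm\sum_{p\in J}\sgn(p)\,x_p
$$
for all $x\in H^2(X;\R)$, with signs independent of $x$ and $J$.

\emph{(b)} There is a 3-cycle meeting every $L_J$ with intersection number $1$. For each essential peg $p$ there is a 3-cycle $B_p$ such that $(L_J-L_\emptyset)\cdot B_p$ is $\pm1$ if $p\in J$ and $0$ otherwise.
\end{Theorem}

\begin{Proof}
Let $L_\emptyset$ be the union of the two copies of $\Theta$ with the part of the neck where $y=s=\theta=0$. The same circles bound at both ends, so $L_\emptyset\cong S^1\times S^2$, and $d\beta$ extends to a nowhere zero closed one-form on it. Take a Weinstein neighbourhood which is standard in the neck. The graphs of small multiples of $d\beta$ are disjoint copies of $L_\emptyset$, lying in the neck at different constant values of $y$. Assign one to each $J$.

Over the slab, the neck is the product of the $(y,\beta)$-annulus with a symplectic four-manifold $X_0$. This has a circle action whose quotient is $\mathbb A$ times an interval, with fixed points $(p,t_p)$. It suffices to replace the cylinder $\{s=\theta=0\}\subset X_0$ by another Lagrangian cylinder, agreeing with it near both ends. The different values of $y$ will keep the results disjoint.

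Outside the windows $X_0$ has the form $k\,ds\wedge d\mu+dt\wedge d\theta$, so the surface
\begin{equation}\label{drift}
s=\mp d_J(t)/k,\qquad \theta=\pm d_J'(t)\,\mu
\end{equation}
is Lagrangian. The coordinates $\theta$ on the two sides of the $i$th window differ by the argument of $f_i$. This has winding number zero on the circle $\{s=0\}$. Pushing that circle over a peg $p$ changes the winding number by $\pm\sgn(p)$, for a universal sign. We use this sign in (\ref{drift}).

Let $m_t\subset\mathbb A$ be the circles given by the first equation of (\ref{drift}), smoothed in $t$ inside the windows. They lie in $|s|<\rho/4$. Just before the $i$th window, modify them by an area-preserving isotopy which pushes them over those pegs of $C_i$ lying in $J$, and over no others. Undo this just after the window. The cylinder $\bigcup m_t\times\{t\}$ misses the fixed points, so it lifts to $X_0$. The winding number of the lift jumps exactly as $\pm d_J'$ does. So we may take the lift to be (\ref{drift}) away from small neighbourhoods of the windows. As $J$ is balanced, it is $\{s=\theta=0\}$ near both ends.

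This defines $L_J$ as a smooth submanifold, and we can prove (a). On $X_0$ the form $\Omega_x$ is $\lambda_-ds\wedge d\mu+d\phi\wedge d\theta$, with $d\phi=0$ in the windows. Its integral over our cylinder is
$$
\pm\int d_J'\,d\phi=\mp\sum_{p\in J}\sgn(p)\,x_p.
$$
The only other contribution comes from cutting off $\zeta$, and is $\pm\int_{\partial\Delta}\zeta=\pm\langle D(x),\Delta\rangle$.

Next we make the cylinder Lagrangian. Let $a(t)$ be the $\Omega$-area of its part below level $t$. This is constant outside the windows and changes by $O(\varepsilon)$ in each. It vanishes near the first end. It also vanishes near the second, by (a) applied to $[\Omega]$, whose defect is zero.

Translate each $m_t$ in the $s$-direction by a small amount. By Stokes' theorem the new value of $a(t)$ depends only on the translation at time $t$, with derivative $k+O(\varepsilon)$. So there is a unique smooth family of translations, of size $O(\varepsilon)$ and zero near the ends, making $a\equiv0$. Now $\Omega$ restricts to the cylinder as $dt\wedge dg$, for a function $g$ vanishing near the ends. Rotating the lift through $-g$ makes it Lagrangian.

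For (b), take a 2-cycle in $Z$ meeting $T$ with intersection number $1$. Its product with $S^1$, in a level where $e_j=0$, is the first cycle. Given an essential peg $p$ of $C_i$, take a 2-chain in $Z$ bounded by the corresponding loop. Its preimage $B_p$ in the level $t=t_i$ is a cycle, since the orbits over the loop are points. The number $L_J\cdot B_p$ is the intersection of the 2-chain with the torus $S^1_\beta\times m_{t_i}$. During the isotopy from $\{s=0\}$ to $m_{t_i}$, this torus crosses the loop once if $p\in J$, and not at all otherwise.
\end{Proof}

\section{Schedules and relations}

Fix a Wall manifold $M$, and let $\Gamma=H_2(M)$ have rank $r$. In this section we prove the following.

\begin{Theorem}\label{integral}
Fix a closed subcone of \emph{(\ref{cone})} with compact base. Every sufficiently large primitive class $\delta\in H^2(M)$ in it is represented by a symplectic form with $c_1=0$.
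\end{Theorem}

This implies Theorem \ref{main}. The classes in question form an open cone, and for $r\ge2$ the rays through large primitive vectors are dense. If the quartic takes both signs, then so does $x^3$ on the half-space $c_2\cdot x>0$, and so (\ref{cone}) is non-empty.

Put $c=c_2\cdot\delta$. All estimates are as $c\to\infty$ in the subcone. Complete $\delta$ to a basis of $H^2(M)$ consisting of vectors of size $O(c)$, and let $\gamma_0,\dots,\gamma_{r-1}$ be the dual basis of $\Gamma$. Thus $\delta(\gamma_0)=1$, $\delta(\gamma_a)=0$ for $a>0$, and $\Phi_M$ is a polynomial in the $\gamma_a$ with coefficients $O(c^3)$.

A \emph{schedule} is a set of neck data with $k\in\Z$, together with lifts $\bt_i\in\Gamma$ of the times, so $t_i=\delta(\bt_i)$. We then regard $w$ at the kinks as lying in $\Lambda\otimes\Gamma$, and require its final value to be $kT\otimes\gamma_0$. A schedule defines a homomorphism
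\begin{equation}\label{embed}
H^2(M)\to H^2(X),\qquad x\mapsto\big(kx(\gamma_0),\,kx(\gamma_0),\,x(\bt_1),\dots,x(\bt_n)\big),
\end{equation}
taking $\delta$ to $[\Omega]$. Let $\Phi$ be the pull-back of $\Phi_X$. We shall first arrange that $\Phi=\Phi_M$, and then use surgery to make (\ref{embed}) an isomorphism.

\subsection*{Building a schedule}
A \emph{rest} is an interval between consecutive kinks on which the slope is zero. Recall that a kink of class $A$ subtracts $A$ from the slope. By Lemma \ref{perturb}, we may use the kinks $+\Sigma$ when $\delta(w)$ is well inside $\cC$, and $-\Sigma$ when it is well inside $-\cC$, provided it is $o(k)$ modulo $T$.

The schedule opens with $K_1,\dots,K_8$ at times $\gamma_0,\dots,8\gamma_0$. The slope $e_8$ then lies in $-\cC\cap\Lambda_0$. By (\ref{model})(iii) there are two lists of the tori $F_j$, with sums $W'$ and $W''$, such that $e_8+W'=W''\in\cC$. Wait until $\delta(w)$ is deep in $-\cC$, and apply the first list with negative signs. Wait until $\delta(w)$ is deep in $\cC$, and apply the second with positive signs. We are now at rest at some $w_*\in\Lambda\otimes\gamma_0$, as deep in $\cC$ as we please. This opening is independent of $\delta$ and $k$. The schedule closes with its time reverse, which leads from $w_*$ to $w=0$ with final slope $-3h$.

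In between we put \emph{cycles}, separated by rests at $w_*$. Fix a list $\Sigma_1,\dots,\Sigma_m$ which begins $F_1,F_2,F_3$, contains every $F_j$, and contains each of $G$ and $V$ once. We choose it so that its sum $W$ lies in $\cC$, with or without $G$. Note that $W^2=\sum W\cdot\Sigma_j>0$.

A cycle of \emph{amplitude} $N$ consists of four successive groups of kinks,
$$
+\Sigma_j\ \text{at}\ \mathbf a_j,\qquad-\Sigma_j\ \text{at}\ \mathbf a_j+\mathbf n_j,\qquad-\Sigma_j\ \text{at}\ \mathbf b_j,\qquad+\Sigma_j\ \text{at}\ \mathbf b_j+\mathbf n_j,
$$
whose times have distinct values under $\delta$. We ask that the $\delta$-length of each group, and each $|\delta(\mathbf n_j)-N|$, be at most a large constant depending only on $m$. Between the second and third groups there is a \emph{far rest} at $w_*-\sum\Sigma_j\otimes\mathbf n_j$, and the cycle returns to rest at $w_*$.

In the outer groups $\delta(w)=\delta(w_*)+O(1)$, and in the inner groups $\delta(w)=\delta(w_*)-NW+O(1)$. We fix $w_*$ deep enough in $\cC$, and then $N_0$ large enough, that Lemma \ref{perturb} supplies all these kinks whenever $N_0\le N=o(k)$. Cycles have amplitude $N_0$ and times differing by multiples of $\gamma_0$, unless we say otherwise.

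Finally, using the last part of Lemma \ref{perturb}, add $-kT$ to the first kink, $kT$ to the second and $3T$ to the last. Then all the conditions on a schedule hold.

\subsection*{Matching the index polynomial}
We have two ways to vary $\Phi$. Regard $\mathrm{Sym}^j\Gamma$ as the forms of degree $j$ on $H^2(M)$ with integer coefficients. By (\ref{cube}) and (\ref{ctwo}), lengthening a rest at $w$ by $\xi\in\Gamma$ adds
\begin{equation}\label{rest}
\xi\,(2+q_w),\qquad q_w=\tfrac12(h\otimes k\gamma_0+w)^2\in\mathrm{Sym}^2\Gamma.
\end{equation}
This lies in $\cS=\mathrm{Sym}^3\Gamma\oplus2\Gamma$.

The second way changes $\Phi$ modulo $\cS$. Let $\sigma$ be a sum of one, two or three elements of the basis $\gamma_0,\gamma_0+\gamma_1,\dots,\gamma_0+\gamma_{r-1}$, with repetitions allowed. A \emph{switch} of type $\sigma$ is a cycle with $\mathbf a_2=\mathbf a_1+\sigma$, and with all other kinks spaced at least $30$ apart. To \emph{throw} it is to subtract $24\gamma_0$ from $\mathbf a_2$. This reverses the order of the kinks $F_1$ and $F_2$.

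\begin{Lemma}\label{switch}
If the schedule contains eleven switches of each type, then after throwing some of them $\Phi_M-\Phi\in\cS$.
\end{Lemma}

\begin{Proof}
As a polynomial in the times, $\Phi$ has cubic coefficients in $\frac16\Z$ and linear coefficients in $\frac1{12}\Z$. So changing times by elements of $24\Gamma$ changes it by an element of $\cS$. Modulo $\cS$, throwing a switch therefore amounts to reversing the order of two kinks in (\ref{cube}) and (\ref{ctwo}) while keeping their times. This changes $x^3$ by $6\int_0^\sigma t(t-\sigma)\,dt=-\sigma^3$ and $c_2\cdot x$ by $2\sigma$, since $F_1\cdot F_2=1$. So it subtracts $P(\sigma)=(\sigma^3-\sigma)/6$ from $\Phi$.

Since $12P(\sigma)\in\cS$, it remains to show that the $P(\sigma)$ span all odd integer-valued polynomials of degree at most three. Let $\xi,\xi',\xi''$ run over the basis above. The span contains $P(\xi)$ and $\xi=P(2\xi)-8P(\xi)$. It also contains the second and third differences of $P$, which are $\xi\xi'(\xi+\xi')/2$ and $\xi\xi'\xi''$.

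The cubic part of an integer-valued polynomial is an integral combination of the monomials $\xi^3/6$, $\xi^2\xi'/2$ and $\xi\xi'\xi''$. So modulo the span we are left with a linear form plus one multiple of $\xi^2\xi'/2$ for each unordered pair $\xi\ne\xi'$. Evaluating on dual basis vectors, and on sums of two of them, shows that this remainder has integer coefficients. Hence it lies in the span too.
\end{Proof}

For later use we let the times lie in $\widetilde\Gamma=\Gamma\oplus\Z^{20}$, with extra basis vectors $\gamma_r,\dots,\gamma_{r+19}$. The actual schedule is the projection to $\Gamma$. Put $\ell_0=\lfloor c^{3/4}\rfloor$, and give every rest the length $\ell_0\gamma_0$ unless we say otherwise. We use the following cycles.
\begin{enumerate}
\item Eleven switches of each type.
\item For all $\xi,\xi'\in\{0,\gamma_0,\dots,\gamma_{r-1}\}$, a cycle with $\mathbf n_1=N_0\gamma_0+\xi$, $\mathbf n_2=N_0\gamma_0+\xi'$ and all other $\mathbf n_j=N_0\gamma_0$.
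\item Two cycles of amplitudes $\lfloor c^{2/3}\rfloor$ and $\lfloor c^{1/3}\rfloor$.
\item The \emph{reservoir}: $\lfloor c^{1/4}\rfloor$ cycles, whose rests initially have length $\gamma_0$.
\item The \emph{ruler}: a string of identical cycles. For each $l\ge0$ with $2^l\le c^{4/5}$, two of the rests between them have lengths $\ell_0\gamma_0$ and $(\ell_0+2^l)\gamma_0$. For each $1\le a\le r+19$ and each $l\ge0$ with $2^l\le c^b$, three have lengths $\ell_0\gamma_0$ and $\ell_0\gamma_0\pm2^l\gamma_a$. The constant $b$ is fixed below.
\end{enumerate}

Let $n_G$ and $n_S$ be the numbers of kinks of genus two and zero. At present $n_G-n_S=-16$. Omitting $G$ from a cycle lowers this by four. Taking $\mathbf a_2=\mathbf a_3$ in a cycle, and replacing the two kinks $F_2,F_3$ at that time by $G$, raises it by one. By altering a bounded number of reservoir cycles in these ways, we arrange that
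\begin{equation}\label{count}
n_G-n_S=\tfrac12b_3(M)-r-21.
\end{equation}

\begin{Prop}\label{match}
For large $c$ we can choose $k$ comparable to $c$, throw switches, and alter the rests outside the ruler, so that $\Phi=\Phi_M$. These rests then have $\delta$-length $O(c^{3/4})$ and, for suitable $b$, coordinates $O(c^{b-1})$.
\end{Prop}

\begin{Proof}
Suppose the reservoir rests at $w_*$ are lengthened by a total $\delta$-length $\ell$. All other intervals have total $\delta$-length $O(c^{4/5})$. For $k,\ell=O(c)$, equations (\ref{cube}) and (\ref{ctwo}) give
$$
c_2\cdot[\Omega]=52k+24\ell+o(c),\qquad[\Omega]^3=4k^3+18k^2\ell+o(c^3).
$$
The first error term is independent of $k$ and $\ell$, and $[\Omega]^3$ has partial derivatives $O(c^2)$. Define the real number $\ell$ by $c_2\cdot[\Omega]=c$. Then
$$
[\Omega]^3=\tfrac34ck^2-35k^3+o(c^3).
$$
The main term rises from $0$ to $c^3/19600$ as $k$ goes from $0$ to $c/70$. So there is an integer $k\le c/70$, comparable to $c$, with $[\Omega]^3=\delta^3+O(c^2)$. For this $k$ we have $\ell\ge c/100$.

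Now apply Lemma \ref{switch}. This changes $c_2\cdot[\Omega]$ and $[\Omega]^3$ by $O(1)$. The linear part of $\Phi_M-\Phi$ is then $2\xi$, where $\xi\in\Gamma$ and $\delta(\xi)=\ell+O(1)$. Lengthen the reservoir rests at $w_*$ by a total of $\xi$, sharing each coordinate as evenly as possible. Their $\delta$-lengths become comparable to $c^{3/4}$. By (\ref{rest}), we are left with
$$
R=\Phi_M-\Phi\in\mathrm{Sym}^3\Gamma,\qquad R(\delta)=O(c^2).
$$

Transferring a length $\xi$ from one of these rests to a far rest at $w$ adds $\xi(q_w-q_{w_*})$ to $\Phi$. For a cycle of amplitude $N$ we have $(q_w-q_{w_*})(\delta)=\frac12N^2W^2+O(N)$, because $h\cdot\Sigma_j=0$. So two transfers of $O(c^{2/3})\gamma_0$, to the cycles (3), reduce $R(\delta)$ first to $O(c^{4/3})$ and then to $O(c^{2/3})$.

Every cubic monomial other than $\gamma_0^3$ has a factor killed by $\delta$. We can therefore write $R=\sum\gamma_a\gamma_{a'}\xi_{aa'}$ with all $\delta(\xi_{aa'})=O(c^{2/3})$. The alternating sum of $q_w$ over the four cycles (2) with $\xi\in\{0,\gamma_a\}$ and $\xi'\in\{0,\gamma_{a'}\}$ is $\gamma_a\gamma_{a'}$. So changing their far rests by $\pm\xi_{aa'}$ removes $R$. All $\delta$-lengths stay positive, since $c^{2/3}=o(c^{3/4})$.

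The terms $\pm2^l\gamma_a$ in the ruler cancel in $\Phi$, by (\ref{rest}). So all coefficients above are bounded by a power of $c$ independent of $b$, and we choose $b$ to exceed its exponent by one.
\end{Proof}

\subsection*{Removing the surplus homology}
Let $\Lambda'=T^\perp\oplus\Z$ be the quotient of $\Lambda$ given by restriction to $Z$ and pairing with $\Delta$. It has rank $22$. It contains $h$, because $\Delta$ and a Lagrangian disc in $\Theta$ form an integral cycle in $Q$. The class $T$ is primitive and orthogonal to $\Lambda'$, while $h$ has pairing $1$ with a difference of two of the $K_i$. So $\Lambda'/\langle h,T\rangle$ is free, with some basis $v_r,\dots,v_{r+19}$.

Modulo $h$ and $T$, the defect of a tuple is $\sum x_iA_i$. At present $\sum A_i\otimes\bt_i$ vanishes in $(\Lambda'/\langle h,T\rangle)\otimes\widetilde\Gamma$, since the extra generators occur only in the lengths of rests. The kinks $K_i$ of the opening and the tori of one reservoir cycle generate $\Lambda$. By adding bounded elements of $\Z^{20}$ to their times, we can therefore arrange that
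\begin{equation}\label{formal}
\sum_iA_i\otimes\bt_i=\sum_{a=r}^{r+19}v_a\otimes\gamma_a.
\end{equation}
This does not change the actual schedule.

Let $\mathbb F$ be the group of formal sums $\sum n_i[i]$ of kinks with $\sum n_i=0$, mapped to $\widetilde\Gamma$ by the times. Call an element of the kernel a \emph{relation}. A set of pegs $J$ \emph{realises} the sum in which $n_i$ is the signed number of its pegs on $C_i$.

\begin{Lemma}\label{relations}
The map $\mathbb F\to\widetilde\Gamma$ is onto. Its kernel has a basis realised by short balanced sets $J$, such that the classes $[L_J]$ and $[L_\emptyset]$ are part of a basis of $H_3(X)$.
\end{Lemma}

\begin{Proof}
Call the difference of two consecutive kinks of type $V$ a \emph{gap}. A basis of $\mathbb F$ is given by the gaps, together with the difference between each other kink and a nearest kink of type $V$.

For each pair $(a,l)$ in the ruler there are two gaps, used for no other pair, whose images differ by $2^l\gamma_a$. Replace the second by the difference $g_{a,l}$, which maps to $2^l\gamma_a$. Every other basis element $g$ has $\gamma_0$-coordinate $O(c^{3/4})$ and other coordinates $O(c^{b-1})$. Binary expansion thus gives relations
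$$
g_{a,l+1}-2g_{a,l}\qquad\text{and}\qquad g-\sum\pm g_{a,l},
$$
where no pair is repeated in the sum. Together with the $g_{a,0}$ they form a basis of $\mathbb F$. So the map is onto, and they form a basis of its kernel, which has rank $n-r-21$.

In each of these relations a gap has coefficient at most $2$ in absolute value. So a kink of type $V$ has coefficient at most $4$. At most one other kink appears, with coefficient $\pm1$. Hence, up to an overall sign, each relation is realised by a set of pegs. On a kink of type $G$ we use a peg fixed in advance, called its first.

The sets are balanced, since they realise relations. A difference $[i]-[j]$ contributes at most $|t_i-t_j|$ to the drift. Each relation involves $O(\log c)$ differences of $\delta$-length $O(c^{4/5})$, so the drift is $o(k)$ and the sets are short.

Each kink of positive genus appears in exactly one relation. The corresponding set contains just one essential peg, which we assign to it. There remain $n_S-r-21$ relations involving only spheres. By (\ref{count}) we can choose a different kink of type $G$ for each of them. Add both of its pegs to the set, and assign the second peg to that set. The two pegs have opposite signs, so neither the relation nor the drift changes.

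The incidence matrix of the sets with the assigned pegs is now triangular, with ones on the diagonal. The claim about $H_3(X)$ follows from Theorem \ref{threads}(b).
\end{Proof}

We can now finish the proof of Theorem \ref{integral}. Map an integral tuple $x$ to its defect and the values $\sum n_ix_i$ of our basis of relations:
\begin{equation}\label{total}
\{\text{integral tuples}\}\longrightarrow\Lambda'\oplus\Z^{n-r-21}.
\end{equation}
The second component is onto, with kernel $\Z^2\oplus\mathrm{Hom}(\widetilde\Gamma,\Z)$. Here $\Z^2$ records $\lambda_\pm$. This kernel is the direct sum of the image of (\ref{embed}), on which the defect vanishes, and $\Z^2\oplus\mathrm{Hom}(\Z^{20},\Z)$. By (\ref{formal}), the defect maps the latter summand isomorphically to $\Lambda'$. So (\ref{total}) is onto, and (\ref{embed}) identifies $H^2(M)$ with its kernel.

By Theorem \ref{neck}, $H^2(X)$ is the kernel of the $T^\perp$ component of (\ref{total}). By Theorem \ref{threads}(a), the remaining components are the evaluations on $S_\emptyset$ and the $S_J$, up to a triangular change of basis. Hence these spheres are part of a basis of $H_2(X)$, and their annihilator is $H^2(M)$.

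Lemma \ref{surgery} now applies to $L_\emptyset$ and the $L_J$. It gives a symplectic Wall manifold $X'$ with $c_1=0$, and an isomorphism $H^2(M)\cong H^2(X')$ taking $\delta$ to the symplectic class. By Proposition \ref{match} this preserves the cubic form and $p_1$. By (\ref{count}),
$$
\chi(X')=-40+2(n_S-n_G)=2+2r-b_3(M),
$$
so $b_3(X')=b_3(M)$. By Wall's theorem \cite[Theorem 5]{Wa}, the isomorphism is induced by a diffeomorphism. \hfill$\square$

\section{Some examples}

\noindent\textbf{(a).} Suppose $p_1\ne0$ and the quartic $x^3(p_1\cdot x)$ is semidefinite. Then $x^3$ vanishes on the hyperplane $p_1\cdot x=0$. For fixed $b_2\ge2$, the Wall invariants not covered by Theorem \ref{main} therefore lie in a proper algebraic subset. In particular, for every $b_3$, a proportion one of them are symplectic Calabi-Yaus when counted in growing boxes. Those with $b_3=0$ are never K\"ahler Calabi-Yaus \cite{STY}. \\

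\noindent\textbf{(b).} Let $N$ be a closed, simply connected, smooth spin four-manifold of signature $\sigma\ne0$. Its intersection form is indefinite \cite{Do}. Write a class on $N\times S^2$ as $x=(u,m)$, so that $x^3=3mu^2$ and $p_1\cdot x=3\sigma m$. The quartic takes both signs, so $N\times S^2$ has a symplectic form with $c_1=0$. This includes $K3\times S^2$, whose usual K\"ahler structure is uniruled. It also includes $(K3\#K3)\times S^2$, although no manifold homotopy equivalent to $K3\#K3$ is almost complex. \\

\noindent\textbf{(c).} Smith, Thomas and Yau proposed the Hard Lefschetz theorem as a way of detecting non-K\"ahler examples. If $M$ satisfies the quartic condition, then so does $M\#(S^2\times S^4)$. This has a non-zero class whose product with all of $H^2$ vanishes. So it is a symplectic Calabi-Yau which is not homotopy equivalent to any K\"ahler manifold. \\

\noindent\textbf{(d).} The proof of Theorem \ref{integral} uses only the Betti numbers of $M$, the range of $\delta^3/c^3$, and the bound $O(c^3)$ on the coefficients of $\Phi_M$. So it also applies when $b_2=1$. Fix $b_3$ and a compact interval in $(0,1/19600)$. Then all but finitely many Wall manifolds with $H^2=\Z\delta$ and $\delta^3/(c_2\cdot\delta)^3$ in that interval are symplectic Calabi-Yaus. \\

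\noindent\textbf{(e).} We have not proved the full existence conjecture in dimension six. Non-spin manifolds, torsion and fundamental groups are not treated. By (\ref{ctwo}), all of our forms satisfy $c_2\cdot[\Omega]>0$, as do the conifold transitions of K\"ahler Calabi-Yaus in \cite{STY}. So the method cannot reach manifolds with $p_1=0$. The constant $19600$ comes from our choice of ends, and we know of no reason for it to be sharp.

\section{Appendix: The K3 model}

Here we prove Proposition \ref{model}. Write
$$
Q=\{pq=z_0^2+z_1^2+z_2^2\}\subset\PP^4.
$$
The circle acts by $(p,q)\mapsto(\lambda p,\lambda^{-1}q)$. Its moment map $y$ vanishes where $|p|=|q|$, and has its extrema at the two \emph{poles} where all $z_i=0$. For small $\epsilon>0$ put
$$
g=z_0z_1z_2-\epsilon(z_0^3+z_1^3+z_2^3),\qquad E=\{g=0\}\subset\PP^2.
$$
The curve $E$ is a smoothed triangle. Its three vanishing circles $m_0,m_1,m_2$ cut it into three annuli. Each annulus contains two of the six \emph{special points} where $\sum z_i^2=0$.

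The surface $Z_0=Q\cap\{g=0\}$ is smooth except at the poles, where it is the cone over $E$. The quotient of its level $y=0$ by the circle is $E$, and the special points are the images of the fixed points. So a simple loop in $E$ missing the special points lifts to a Lagrangian torus in this level. Likewise an arc joining two of them lifts to a Lagrangian sphere.

Let $b(y)$ be an even cut-off function, equal to $0$ for $|y|\le y_0$ and to $1$ near the poles. Let $g'$ be a small cubic form such that $Q\cap\{g+g'=0\}$ is smooth. Then
$$
Z(g')=Q\cap\{g+b(y)g'=0\}
$$
is symplectic, and symplectically isotopic to that surface. All the $Z(g')$ contain the region $Z_{\mathrm{mid}}=Z_0\cap\{|y|\le y_0\}$. By Moser's argument, a path of such $g'$ gives a symplectomorphism which is the identity on $Z_{\mathrm{mid}}$. We take $Z=Z(\epsilon'(p^3+q^3))$ with $0<\epsilon'\ll\epsilon$.

\subsection*{Real loci}
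In the chart $z_0=1$, put $z_1=z$ and $z_2=\bar z$. Then $g=|z|^2-\epsilon(1+2\Ree z^3)$, and the quadric is $pq=1+2\Ree z^2$. Let $\mathbb D$ be the small disc on which $g\le0$; its boundary is $m_0$. Define
$$
\Theta=\{z\in\mathbb D,\ q=\bar p\}\subset Q.
$$
This solid torus is fixed by the antisymplectic involution $\iota$ which conjugates all coordinates and swaps $p\leftrightarrow q$ and $z_1\leftrightarrow z_2$. The involution preserves $Z$ and commutes with the circle action. The equivariant Weinstein theorem gives our coordinates near $T=\partial\Theta$, with $\beta$ the circle coordinate and $y$ its moment map.

Both $3h$ and the relative Chern class of the normal bundle change sign under $\iota$. Their difference comes from $H^1(T;\R)$, on which $\iota$ acts trivially. So they are equal, proving (i).

Now take $p,q$ real and positive instead, with $p/q=e^{2v}$. The equation of $Z$ becomes
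$$
-g\,(1+2\Ree z^2)^{-3/2}=2\epsilon'\,b(y)\cosh3v.
$$
The left side vanishes on $\partial\mathbb D$. For small $\epsilon$, its only critical point in $\mathbb D$ is a non-degenerate maximum. Where $b\ne1$ the right side is $C^1$-small. So the solutions form a sphere, which is Lagrangian as the fixed set of another antisymplectic involution. Permuting the $z_i$ gives Lagrangian spheres $R_1,R_2\subset Z\backslash T$, meeting the level $y=0$ transversally in lifts of $m_1,m_2$.

\subsection*{Rational curves}
Take a generic point of $E$. Let $\{l=0\}$ be the line joining it to a special point; this is transverse to $E$. For $g'$ a small multiple of $(p^2+q^2)l$, the surface $Z(g')$ is smooth. It contains the conic lying over the generic point, and the line $\{q=0\}$ over the special point. These meet once, transversally, at a pole. Smoothing their union gives a symplectic sphere of area $3$. Transport both this sphere and the conic to $Z$.

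In $Z_{\mathrm{mid}}$ the conic is the circle orbit of a path transverse to the levels of $y$. Any such path which misses the fixed points gives a symplectic cylinder. So for any small $U$ we can reroute both spheres to meet $U$ as in (iv). In particular $T^\perp$ contains a class of area one.

\subsection*{The diffeomorphism $\psi$}
By Moser's argument, applied equivariantly, we can identify $(Z,\omega,\iota)$ with a Ricci-flat K3 surface with a real structure. Then $T$ is special Lagrangian. After hyperk\"ahler rotation it is an elliptic curve, hence primitive, and $\omega$ is the real part of the holomorphic two-form. (See \cite{BPV} for the facts about K3 surfaces used here.)

Perturb the class of the imaginary part to be very general in $\langle h,T\rangle^\perp$. The elliptic pencil persists and the Picard group becomes $\Z T$, so all fibres are irreducible. Moser's argument identifies the new real part with $\omega$. The fibres near $T$ are then graphs of closed one-forms whose classes fill a neighbourhood of zero, so one of them is Hamiltonian isotopic to $T$.

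Thus $T$ is a regular fibre of a Lagrangian fibration $\pi\colon Z\to S^2$ with irreducible fibres. By uniqueness of Weinstein neighbourhoods, after a Hamiltonian isotopy and a shrinking of $U$, the fibres in $U$ are the tori on which $(y,s)$ is constant. So a form $\kappa$ as in (ii) is the pull-back of a two-form of integral $\pm1$.

Let $B^\circ$ be the set of regular values, and $\mathcal L\subset T^*B^\circ$ the period lattice \cite{Du}. Our class of area one is orthogonal to all fibres, which are irreducible. So it is represented over $B^\circ$, and defines an element of $H_1(B^\circ;\mathcal L)\cong H^1_c(B^\circ;\mathcal L)$. This is the class of a compactly supported section $\zeta$ of $T^*B^\circ/\mathcal L$. Up to sign, $\int d\zeta$ is the area of the cycle, namely one.

We may take $\zeta=0$ near $\pi(T)$. After fixing its sign and adding a one-form compactly supported in $B^\circ\backslash\pi(T)$, we have $\pi^*d\zeta=\kappa$. Fibrewise translation by $\zeta$ is the map $\psi$ of (ii).

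\subsection*{The marked Lagrangians}
Take two close parallel loops in $E$, crossing each $m_i$ once, and straight in $U$. Their lifts, marked $+$ and $-$, are $F_1$ and $F_3$. Orient the $R_i$ so that $F_1\cdot R_i=1$.

Going round $E$ from $m_0$, join the six special points in order by five arcs which miss $m_0$. They lift to an $A_5$ chain of Lagrangian spheres $S_1,\dots,S_5$. The only intersections of these with the $R_i$ are $R_1\cdot S_2=R_2\cdot S_4=1$.

Each region $Z_\pm=\{\pm y>0\}$ is a Milnor fibre of the cubic cone. Its homology has radical $\langle T,F_1\rangle$ and quotient $E_6$. It is generated by Lagrangian vanishing cycles lying outside $Z_{\mathrm{mid}}$. Up to sign, their classes are conjugate under the group generated by their Dehn twists \cite[\S3]{AGV}.

Let $\mathcal W$ be the group generated by the twists in these vanishing cycles and in the $S_i$. It is supported away from $U$ and fixes the class $F_1$. For each sphere $R$ in the $\mathcal W$-orbit of $R_1$ or $R_2$, the torus $\tau_R(F_1)$ is a marked Lagrangian of class $F_1+R$. We claim that these, with $F_1$ and $F_3$, span $\Lambda_0$. The $F_j$ will be finitely many of them which span, including $F_2=\tau_{R_1}(F_1)$ and $F_4=\tau_{R_2}(F_1)$.

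The span $\Lambda_1$ is $\mathcal W$-invariant and contains $R_1$ and $R_2$. By the Picard-Lefschetz formula it contains $S_2$, and hence all the $S_i$. It also contains $(R_1\cdot S)S$ for each vanishing cycle $S$ in $Z_\pm$. The numbers $R_1\cdot S$ have greatest common divisor one, since $R_1\cdot F_1=1$. By conjugacy, $\Lambda_1$ contains $H_2(Z_\pm)$.

The lattice $\langle h,T\rangle^\perp/T$, formed in $H^2(Z)$, has rank $19$ and discriminant $6$. In it, $R_1$, the $S_i$ and $H_2(Z_\pm)$ span the sum of a hyperbolic plane and $E_6\oplus E_6\oplus A_5$. This has discriminant $54$, and so index $3$. Comparing intersection numbers with $F_1$ and the $S_i$ gives
\begin{equation}\label{glue}
3(R_1-R_2)=-S_1-2S_2+2S_4+S_5+S'\quad\text{in }H_2(Z),
\end{equation}
for some $S'\in H_2(Z_+)+H_2(Z_-)$. The $A_5$ part is not divisible by $3$, so $R_2$ lies outside the index three sublattice. Hence $\Lambda_1$ maps onto $\langle h,T\rangle^\perp$.

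It remains to generate the kernel $H^1(T)$. This is detected by pairing with $\Delta$ and with any 2-chain $\Delta'$ bounded by a $\beta$-circle. Take $\Delta'$ to be the disc over a short arc from $m_0$ to the first special point. The class $F_1-F_3$ lies in the kernel, and pairs to $\pm1$ with $\Delta$ and to $0$ with $\Delta'$. The difference of the two sides of (\ref{glue}) also lies in the kernel. It pairs to $\pm1$ with $\Delta'$, which meets $S_1$ once and misses the other terms. So $\Lambda_1=\Lambda_0$.

Let $G$ be the Lagrangian surgery \cite{Po} of $R_1\cup F_1\cup F_3$ at its two positive double points. Let $V$ be the lift of an embedded arc which joins the two special points between $m_1$ and $m_2$, after spiralling eight times round $E$ in the direction of our loops. Mark half of its cylinders with each sign.

The class $F_1$ is represented in a level $y>0$, so it vanishes on the pieces of $V$. Now consider
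$$
W_N=N^2F_1+N(F_2+F_4).
$$
It is $N$ or $2N$ on each piece of $V$, and $2N$ on $F_1$ and $F_3$. It is $N^2+O(N)$ on $G$ and on the other $F_j$. So for large $N$ it lies in $\cC$, even after adding any fixed class. This proves (iii).

Finally take six conics and two spheres of area $3$. Their total area is $18=3h^2$, so $\sum K_i-3h\in\Lambda_0$. Reroute three of the conics in the region $\rho<y<y_0$, so that they wind $N^2$, $N$ and $N$ times round $E$. This adds those multiples of $F_1$ to their classes. Then apply $\tau_{R_1}$ to the second and $\tau_{R_2}$ to the third. Now $\sum K_i-3h$ is $W_N$ plus a class independent of $N$, which proves (iv). \hfill$\square$

\end{document}
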